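\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lm}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[prop]{Example}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\vol}{vol}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fd}{\mathfrak{d}}

\title{Crepant resolutions of symplectic orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
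With a view to constructing symplectic Calabi-Yau manifolds, we prove the conjecture of Fine and Panov that every six-dimensional symplectic Calabi-Yau orbifold has a crepant symplectic resolution. No further condition is placed on the isotropy groups or the singular set. The resolution has the fundamental group of the underlying space of the orbifold, and its Betti numbers are those of Chen-Ruan cohomology. The construction applies in any dimension, provided the equivariant Hilbert schemes of the isotropy representations are crepant resolutions. Both the local models and the symplectic form are expressed through the trace map from coinvariant to invariant functions on an \'etale proper groupoid.
\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}
\subsection{Motivation and background}

In this paper, we show how to resolve a six-dimensional symplectic orbifold with special unitary isotropy without changing its canonical bundle. The question arises in the search for closed symplectic manifolds with vanishing first Chern class. Orbifolds with this property are plentiful. For instance, the twistor space of any closed oriented hyperbolic four-orbifold is one. Fine and Panov~\cite{FP} resolved a class of these twistor spaces with isotropy groups $\Z/2$ and $(\Z/2)^2.$ They deduced that every finitely presented group is the fundamental group of a symplectic Calabi-Yau six-manifold. They went on to conjecture that every six-dimensional symplectic Calabi-Yau orbifold has a crepant symplectic resolution~\cite[Conjecture~21]{FP}. Their method is toric, and they expected it to cover abelian isotropy groups.

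The local problem is solved by algebraic geometry. For a finite group $\Gamma \subset SL_3(\C),$ the $\Gamma$-Hilbert scheme is a crepant resolution of $\C^3/\Gamma$ by the theorem of Bridgeland, King and Reid~\cite{BKR}. Two difficulties stand in the way of a global construction. First, the transition maps of a symplectic orbifold are not holomorphic, so they need not lift to the local resolutions. Second, the local K\"ahler forms must be reconciled along singular surfaces that run into points with larger isotropy. Neither difficulty can be eased by blowing up further, because that would change the canonical bundle.

We write our formulas using the trace from the treatment of differential forms on orbifolds by Solomon and Tukachinsky~\cite{ST}, which builds on work of Behrend~\cite{Behrend}. There, the forms on an \'etale proper groupoid have two descriptions, as invariants and as coinvariants, and the trace $t_*s^*$ identifies the second with the first. A coinvariant is represented by local data that satisfy no matching condition. The local data for our symplectic form are similarly free. We write down cut-off exponentials of local K\"ahler potentials, each chosen without regard to the others, and regard them as a single function $b_k$ on the objects of the groupoid. The form on the resolution is
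\begin{equation}\label{eq:intro}
\omega + \frac1k\, dd^c \log\big(t_*s^*b_k\big), \qquad k \gg 0.
\end{equation}
Nondegeneracy comes from an inequality for the logarithm of a trace, which does not require an integrable complex structure. The trace also describes the local models, since the $\Gamma$-Hilbert scheme is the blow-up of the discriminant ideal of the trace pairing.

\subsection{Statement of results}

Our orbifolds are closed, connected and effective. For an orbifold $\X,$ we write $|\X|$ for the underlying space and $\Sigma \subset |\X|$ for the set of points with non-trivial isotropy. A symplectic orbifold is Gorenstein if its isotropy groups act with complex determinant one, and Calabi-Yau if its canonical bundle is trivial. The second condition implies the first. Symplectic resolutions, crepancy, twisted sectors and local models are defined in Section~\ref{sec:orb}. In dimension six, each twisted sector of a Gorenstein orbifold is a closed oriented surface or a point, and the points come in pairs.

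Our main result proves the conjecture of Fine and Panov and computes the basic invariants of the resolution.

\begin{thm}\label{thm:main}
Let $(\X,\omega)$ be a Gorenstein symplectic orbifold of dimension six, and let $U \subset |\X|$ be an open neighborhood of $\Sigma.$ There is a symplectic resolution $\pi : Y \to |\X|$ supported in $U$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item\label{it:crep}
The resolution is crepant. In particular, if $\X$ is Calabi-Yau, then $c_1(Y) = 0$ in $H^2(Y;\Z).$
\item\label{it:model}
The resolution is modeled on the equivariant Hilbert schemes of the normal representations of $\X.$
\item\label{it:pi1}
The map $\pi$ induces an isomorphism of fundamental groups.
\item\label{it:betti}
Suppose the twisted sectors of $\X$ consist of $2p$ points and $c$ surfaces of genera $g_1,\ldots,g_c.$ Then
\[
b_1(Y) = b_1(|\X|), \quad b_2(Y) = b_2(|\X|) + c + p, \quad b_3(Y) = b_3(|\X|) + 2\sum_{i=1}^c g_i.
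\]
\end{enumerate}
\end{thm}

Part~\ref{it:betti} says that $Y$ has the Betti numbers of the Chen-Ruan cohomology~\cite{CR} of $\X.$ Thus, it is a McKay correspondence for symplectic six-orbifolds. Combining Theorem~\ref{thm:main} with Example~\ref{ex:twistor} below removes all restrictions on isotropy from the construction of~\cite{FP}.

\begin{cor}
The twistor space of any closed oriented hyperbolic four-orbifold $\cO$ has a crepant resolution, which is a closed symplectic Calabi-Yau six-manifold with fundamental group $\pi_1(|\cO|).$
\end{cor}

The existence statement in Theorem~\ref{thm:main} follows from a result valid in all dimensions. Roughly, a natural family of ideals assigns to each quotient singularity an ideal, compatibly with linear isomorphisms and with passage to nearby points. See Definition~\ref{dfn:nat}.

\begin{thm}\label{thm:gen}
Let $(\X,\omega)$ be a symplectic orbifold, and let $U$ be an open neighborhood of $\Sigma.$ Suppose a natural family of ideals is defined on all normal representations of $\X,$ and its blow-up is smooth for each of them. Then $\X$ has a symplectic resolution supported in $U$ and modeled on these blow-ups. If the blow-ups are crepant, so is the resolution.
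\end{thm}

In particular, we will see that Theorem~\ref{thm:main}\ref{it:crep}-\ref{it:pi1} hold in any dimension whenever the equivariant Hilbert schemes of the normal representations are crepant resolutions.

\subsection{Outline}
Section~\ref{sec:pos} fixes conventions and proves two positivity lemmas. In Section~\ref{sec:orb}, we define resolutions and natural families of ideals, and we exhibit equivariant Hilbert schemes as blow-ups of such a family. That section ends with a comparison to earlier work. Section~\ref{sec:res} puts the orbifold in a normal form along its strata, glues the local resolutions, and proves that~\eqref{eq:intro} is symplectic. Theorems~\ref{thm:main} and~\ref{thm:gen} are deduced in Section~\ref{sec:proofs}.

\section{Positivity and traces}\label{sec:pos}

\subsection{Almost complex conventions}
Let $(M,J)$ be an almost complex manifold. A map of almost complex manifolds is called holomorphic if its differential is complex linear. For a $2$-form $\eta,$ abbreviate $\eta[v] = \eta(v,Jv).$ We say $\eta$ is \textbf{positive}, or \textbf{tames} $J,$ if $\eta[v] > 0$ for all $v \neq 0.$ A positive form is nondegenerate. A \textbf{tame pair} $(\omega,J)$ consists of an almost complex structure and a closed positive $2$-form. It determines the $J$-invariant metric
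\[
g(u,v) = \tfrac12\big(\omega(u,Jv) + \omega(v,Ju)\big).
\]
For a function $f,$ put $d^cf = -\frac14\, df\circ J.$ So, $dd^c|w|^2$ is the standard symplectic form on $\C^n.$ The operator $dd^c$ on functions commutes with pull-back by holomorphic maps, and
\begin{equation}\label{eq:square}
(df\wedge d^cf)[v] = \tfrac14\big(df(v)^2 + df(Jv)^2\big) \geq 0.
\end{equation}

The next lemma is Thurston's argument~\cite{Thurston} in the form used by Gompf~\cite{Gompf}.

\begin{lm}\label{lm:thurston}
Let $f : M \to S$ be holomorphic, let $\sigma$ be a positive $2$-form on $S,$ and let $\eta$ be a $2$-form on $M$ that is positive on $\ker df.$ Fix a metric on $M$ and a compact set $Q \subset M.$ There are $k_0,\lambda > 0,$ such that
\[
(kf^*\sigma + \eta)[v] \geq \lambda|v|^2, \qquad v \in TM|_Q,\quad k \geq k_0.
\]
\end{lm}
\begin{proof}
On the unit sphere bundle over $Q,$ the function $f^*\sigma[v]$ is nonnegative. It is strictly positive on the compact set where $\eta[v] \leq 0.$ So, $(k_0f^*\sigma + \eta)[v]$ has a positive minimum for some $k_0 > 0,$ and the minimum does not decrease as $k_0$ grows.
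\end{proof}

\subsection{The trace}\label{ssec:trace}
We present an orbifold $\X$ by an \'etale proper groupoid with objects $X_0,$ arrows $X_1,$ and source and target maps $s,t.$ Each $x \in X_0$ has arbitrarily small neighborhoods on which the groupoid restricts to the action groupoid of the isotropy group $\Gamma_x.$ We call these \textbf{charts} centered at $x.$ A tensor on $\X$ is a tensor on $X_0$ whose pull-backs by $s$ and $t$ agree. We regard functions on $\X$ also as functions on $|\X|.$

For a compactly supported smooth function $b$ on $X_0,$ the \textbf{trace} is
\[
\Tr b = t_*s^*b, \qquad (\Tr b)(x) = \sum_{t(\gamma) = x} b(s(\gamma)).
\]
It is a smooth function on $\X$ by~\cite[Section~4.1]{ST}, where the map is denoted by $J.$ For the action groupoid of a finite group $\Gamma,$ we have $\Tr b = \sum_{\gamma\in\Gamma} b\circ\gamma,$ and no support condition is needed. The following inequality, applied to the summands of a trace, is what allows us to use $\Tr$ in a nonlinear problem.

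\begin{lm}\label{lm:logsum}
Let $f_1,\ldots,f_r,$ be positive smooth functions on an almost complex manifold, and let $f = \sum f_i.$ For any $2$-form $\eta$ and tangent vector $v,$
\[
(\eta + dd^c\log f)[v] \geq \sum_i \frac{f_i}{f}\,(\eta + dd^c\log f_i)[v].
\]
\end{lm}
\begin{proof}
Put $\lambda_i = f_i/f.$ Then $d^c\log f = \sum\lambda_i\, d^c\log f_i.$ Differentiating and using $\sum d\lambda_i = 0,$ we get
\[
dd^c\log f = \sum_i\lambda_i\, dd^c\log f_i + \sum_i\lambda_i\, d\log\lambda_i\wedge d^c\log\lambda_i.
\]
The claim follows from~\eqref{eq:square} and $\sum\lambda_i = 1.$
\end{proof}

\section{Symplectic orbifolds and local models}\label{sec:orb}

\subsection{Symplectic resolutions}
Let $(\X,\omega)$ be a symplectic orbifold of dimension $2n,$ and let $J$ be an almost complex structure on $\X$ tamed by $\omega.$ Any two such structures are homotopic. So, up to isomorphism, the following objects do not depend on $J.$

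The \textbf{normal representation} at $x\in X_0$ is the pair $(N_x,\Gamma_x),$ where $N_x$ is the unique invariant complement to the fixed subspace in the complex representation $T_xX_0.$ The \textbf{canonical bundle} $K_\X$ is the bundle of $(n,0)$-forms. We call $\X$ \textbf{Gorenstein} if $\Gamma_x\subset SL(N_x)$ for all $x.$ In this case, $K_\X$ descends to a topological line bundle on $|\X|,$ denoted the same way. We call $\X$ \textbf{Calabi-Yau} if $K_\X$ has a nowhere vanishing invariant section. Equivalently, $c_1$ vanishes in the integral cohomology of the orbifold.

\begin{ex}\label{ex:twistor}
The twistor space of hyperbolic four-space carries a symplectic form, a compatible almost complex structure, and a nowhere vanishing $(3,0)$-form, all invariant under orientation preserving isometries. So, the twistor space $\X$ of a closed oriented hyperbolic four-orbifold $\cO$ is Calabi-Yau. Moreover, $\pi_1(|\X|) = \pi_1(|\cO|).$ See~\cite[Sections~1 and~2.1]{FP}.
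\end{ex}

\begin{ex}
The first Chern class of $T^6/\{\pm1\}$ vanishes rationally, but this orbifold is not Gorenstein, and $\C^3/\{\pm1\}$ has no crepant resolution. So, the Calabi-Yau condition must be taken over the integers, as it is for manifolds in~\cite{FP}.
\end{ex}

\begin{dfn}\label{dfn:res}
A \textbf{symplectic resolution} of $(\X,\omega)$ \textbf{supported in} $U$ consists of a closed symplectic manifold $(Y,\omega_Y),$ a continuous surjection $\pi : Y\to|\X|,$ and almost complex structures $J$ on $\X$ and $J_Y$ on $Y$ tamed by $\omega$ and $\omega_Y$ respectively, such that
\begin{enumerate}
\item
$\pi^{-1}(|\X|\setminus\Sigma)$ is dense, and $\pi$ maps it to $|\X|\setminus\Sigma$ by a holomorphic diffeomorphism;
\item
$\omega_Y = \pi^*\omega$ outside $\pi^{-1}(U).$
\end{enumerate}
The resolution is \textbf{crepant} if $\X$ is Gorenstein and the isomorphism $\pi^*K_\X\to K_Y$ given by $d\pi$ over $|\X|\setminus\Sigma$ extends to an isomorphism of topological line bundles on $Y.$
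\end{dfn}

The \textbf{inertia space} of $\X$ is the space of pairs $(x,\gamma)$ with $\gamma\in\Gamma_x,$ modulo conjugation by arrows. Its connected components with $\gamma\neq1$ are the \textbf{twisted sectors}. If $\gamma$ has eigenvalues $e^{2\pi i\alpha_j}$ with $0\leq\alpha_j<1,$ its \textbf{age} is $\sum\alpha_j.$ Suppose $\X$ is Gorenstein of dimension six and $\gamma\neq1.$ If $\gamma$ fixes a complex line, it has age one and its sector is a closed oriented surface. Otherwise, its sector is a point, and the ages of $\gamma$ and $\gamma^{-1}$ are one and two in some order.

\subsection{Natural families of ideals}
By a \textbf{linear pair} $(W,\Gamma)$ we mean a finite dimensional complex vector space $W$ and a finite subgroup $\Gamma\subset GL(W)$ with $W^\Gamma=0.$ An isomorphism of linear pairs is a linear isomorphism that conjugates one group to the other. Let $w\in W$ have stabilizer $H,$ and write $W = W^H\oplus W'$ as a representation of $H.$ The linear pair $(W',H)$ is the \textbf{slice} at $w.$

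\begin{dfn}\label{dfn:nat}
Consider a class of linear pairs closed under isomorphisms and slices. A \textbf{natural family of ideals} on this class consists of ideals $I(W,\Gamma)\subset\C[W]^\Gamma$ such that
\begin{enumerate}
\item\label{it:iso}
$I(0,1)=\C,$ and every isomorphism of linear pairs identifies their ideals;
\item\label{it:slice}
if $(W',H)$ is the slice at $w,$ then $I(W,\Gamma)$ and $I(W',H)$ generate the same ideal in the local ring of $W/H = W^H\times W'/H$ at $w.$
\end{enumerate}
We write $r : R(W,\Gamma)\to W/\Gamma$ for the blow-up of $I(W,\Gamma).$
\end{dfn}

The map $W/H\to W/\Gamma$ is a local biholomorphism at $w.$ So, condition~\eqref{it:slice} gives a biholomorphism
\begin{equation}\label{eq:product}
R(W,\Gamma)\simeq W^H\times R(W',H) \qquad\text{over a neighborhood of } w.
\end{equation}
In particular, $r$ is an isomorphism over the set of free orbits, whose preimage is dense. By condition~\eqref{it:iso}, isomorphisms of linear pairs lift to the blow-ups, and the centralizer of $\Gamma$ in $GL(W)$ acts algebraically on $R(W,\Gamma).$

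A smooth blow-up $R = R(W,\Gamma)$ is \textbf{crepant} if $\Gamma\subset SL(W)$ and a constant holomorphic volume form $\vol_W$ extends from the set of free orbits to a nowhere vanishing holomorphic form $\vol_R$ on $R.$

A symplectic resolution is \textbf{modeled on} the blow-ups if the following holds at each $x\in X_0.$ There is a chart $D\times B$ centered at $x,$ with $D$ a ball on which $\Gamma_x$ acts trivially and $B$ a ball in $N_x,$ and there is a diffeomorphism
\[
\pi^{-1}(D\times B/\Gamma_x)\simeq D\times r^{-1}(B/\Gamma_x)
\]
over $D\times B/\Gamma_x$ that embeds each $\{z\}\times r^{-1}(B/\Gamma_x)$ holomorphically in $(Y,J_Y).$ Thus, the fibers of $\pi$ are projective varieties whose smooth strata are symplectic submanifolds.

\subsection{Equivariant Hilbert schemes}
Let $\Gamma\subset GL(W)$ have order $m.$ A $\Gamma$-cluster is an invariant finite subscheme of $W$ whose coordinate ring is the regular representation. The \textbf{equivariant Hilbert scheme} $\Hilb(W,\Gamma)$ is the closure of the set of free orbits in the scheme of $\Gamma$-clusters, with the reduced structure~\cite{Nakamura}. We use the following result.

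\begin{prop}[{\cite[Theorem~1.2]{BKR}}]\label{prop:BKR}
If $\Gamma\subset SL(W)$ and $\dim W\leq3,$ then $\Hilb(W,\Gamma)$ is smooth and is a crepant resolution of $W/\Gamma.$
\end{prop}

Let $\fd(W,\Gamma)\subset\C[W]^\Gamma$ be the ideal generated by the Gram determinants of the trace pairing,
\[
\det\big(\Tr(f_af'_b)\big)_{a,b=1}^m, \qquad f_a,f'_b\in\C[W].
\]
Enumerate $\Gamma=\{\gamma_1,\ldots,\gamma_m\}$ and put $\Delta(f)=\det(f_a\circ\gamma_b).$ We have
\begin{equation}\label{eq:gram}
\Tr(f_af'_b)=\sum_{j=1}^m (f_a\circ\gamma_j)(f'_b\circ\gamma_j).
\end{equation}
So, the generators of $\fd(W,\Gamma)$ are the products $\Delta(f)\Delta(f'),$ and a Gram matrix of any size has rank at most $m.$ The first part of the next lemma is a variant of descriptions given by Haiman~\cite{Haiman} and Yasuda~\cite{Yasuda}.

\begin{lm}\label{lm:hilb}\leavevmode
\begin{enumerate}
\item\label{it:blow}
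The blow-up of $W/\Gamma$ along $\fd(W,\Gamma)$ is $\Hilb(W,\Gamma).$
\item\label{it:natural}
Fix a positive integer $M.$ The ideals $\fd(W,\Gamma)^{M/|\Gamma|}$ form a natural family on the class of linear pairs with $|\Gamma|$ dividing $M.$
\end{enumerate}
\end{lm}
\begin{proof}
To prove part~\eqref{it:blow}, choose generators $f_1,\ldots,f_q,$ of $\C[W]$ as a $\C[W]^\Gamma$-module. The invariant part of the coordinate ring of a family of clusters over a scheme $T$ is $\cO_T.$ So, such a family amounts to a morphism $T\to W/\Gamma$ and a locally free quotient of $\C[W]\otimes_{\C[W]^\Gamma}\cO_T,$ such that the kernel is an invariant ideal and the fibers are regular representations. These are closed conditions on a rank $m$ quotient of $\cO_T^q.$ Hence, the scheme of clusters is a closed subscheme of the product of $W/\Gamma$ with a Grassmannian. The Pl\"ucker coordinates of a free orbit $\Gamma w$ are the numbers $\Delta(f_{a_1},\ldots,f_{a_m})(w).$ Their pairwise products generate $\fd(W,\Gamma)$ by multilinearity. Composing with the second Veronese embedding, we identify $\Hilb(W,\Gamma)$ with the closure of the graph of the rational map defined by generators of $\fd(W,\Gamma).$ This closure is the blow-up.

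In part~\eqref{it:natural}, only the slice condition needs proof. Let $(W',H)$ be the slice at $w.$ Let $\widehat\cO$ be the completed local ring of $W/H$ at $w,$ which is also that of $W/\Gamma.$ By multilinearity, the ideal of Gram determinants of a given size commutes with extension of scalars. The module $\C[W]\otimes_{\C[W]^\Gamma}\widehat\cO$ is the direct sum of the completed local rings of $W$ at the $[\Gamma:H]$ points of $\Gamma w.$ The summands are orthogonal for the trace pairing, and each is isomorphic to $\C[W]\otimes_{\C[W]^H}\widehat\cO$ with the trace pairing of $H.$

To generate the ideal, it suffices to take each $f_a$ and $f'_b$ in a single summand. The Gram matrix is then block diagonal, with possibly rectangular blocks of rank at most $|H|.$ Its determinant vanishes unless every block is square of size $|H|.$ Therefore,
\[
\fd(W,\Gamma)\,\widehat\cO=\fd(W,H)^{[\Gamma:H]}\,\widehat\cO.
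\]
Since $\C[W]=\C[W^H]\otimes\C[W'],$ the ideal $\fd(W,H)$ is generated by $\fd(W',H).$ Raising both sides to the power $M/|\Gamma|$ and using the faithful flatness of completion, we obtain the slice condition.
\end{proof}

\subsection{Historical context}

The problem of resolving symplectic singularities was raised by Gromov~\cite{Gromov}. Isolated orbifold singularities were resolved by McCarthy-Wolfson~\cite{MW} in dimension four and by Cavalcanti-Fern\'andez-Mu\~noz~\cite{CFM} in general. Mu\~noz-Rojo~\cite{MR} resolve fiberwise when the isotropy is constant along each component of the singular set. Arbitrary symplectic four-orbifolds are treated by Chen~\cite{Chen} and Mart\'in-Merch\'an-Rojo~\cite{MMR}. Niederkr\"uger-Pasquotto~\cite{NP1,NP2} resolve torus quotients by repeated symplectic cuts, and Abouzaid-Bai~\cite{AB} resolve normally complex orbifolds in the smooth category. These last two procedures do not preserve the canonical bundle in general.

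The closest precedents for crepant resolution along strata that meet one another are the construction of Fine-Panov~\cite{FP} and Voisin's punctual Hilbert scheme of a symplectic four-manifold~\cite{Voisin}. Each concerns a particular family of singularities. In dimension six, Theorem~\ref{thm:main} allows all finite subgroups of $SU(3),$ including non-abelian groups with non-isolated singularities.

Several ingredients of our proof have a history of their own. The normal form in Section~\ref{sec:res} is a version for tame pairs of the straightened metrics of Bai-Xu~\cite{BX}, and its $2$-form is Sternberg's coupling form~\cite{Sternberg}. In complex analysis, patching potentials so that each is cut off only where another dominates goes back to Richberg~\cite{Richberg}. Demailly~\cite{Demailly} does this with logarithms of sums, and Varouchas~\cite{Varouchas} constructs K\"ahler metrics on singular spaces from continuous potentials.

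\section{Construction of the resolution}\label{sec:res}

\subsection{Main definitions}\label{ssec:defs}
We now define the manifold $Y$ and its symplectic form. The lemmas needed along the way are stated as they arise, and their proofs occupy Sections~\ref{ssec:straight}-\ref{ssec:form}. Throughout, $\X,$ $U,$ and the natural family $I,$ are as in Theorem~\ref{thm:gen}.

\subsubsection{Straight pairs}
Let $(W,\Gamma)$ be a linear pair with an invariant Hermitian metric, whose real part we denote by $(\cdot\,,\cdot).$ Let $K$ be the centralizer of $\Gamma$ in $U(W).$ Let $D$ be a manifold with a tame pair $(\omega_D,J_D),$ and let $A$ be a $1$-form on $D$ with values in the Lie algebra of $K.$ Write $(z,w)$ for points of $D\times W$ and $\pr$ for the projection to $D,$ and put
\[
\theta=dw+Aw.
\]
The \textbf{model pair} $(\omega,J)$ on $D\times W$ is defined by
\begin{equation}\label{eq:model}
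d\pr\circ J=J_D\circ d\pr,\qquad \theta\circ J=i\theta,\qquad \omega=\pr^*\omega_D+dd^c|w|^2.
\end{equation}
It is $\Gamma$-invariant. The same formulas make sense on any Hermitian vector bundle with a unitary connection. Since $A$ is skew, $d|w|^2=2(w,\theta)$ and $d^c|w|^2=\frac12(iw,\theta).$ So, if $\Phi$ is the curvature of $d+A,$ then
\begin{equation}\label{eq:coupling}
\omega(u,v)=(i\theta(u),\theta(v))+\pr^*\omega_D(u,v)+\tfrac12\big(iw,\pr^*\Phi(u,v)\,w\big).
\end{equation}
In particular, the model pair is tame near $D\times\{0\}.$

\begin{dfn}
Let $(\omega,J)$ be a tame pair on $\X.$ A \textbf{straight chart} is a chart centered at a point $x,$ together with a $\Gamma_x$-equivariant diffeomorphism to a product of balls $D\times B\subset D\times W$ that takes $x$ to $(0,0)$ and $(\omega,J)$ to a model pair. The pair is \textbf{straight at} $x$ if such a chart exists, and \textbf{straight} if it is straight at every point.
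\end{dfn}

In a straight chart, $(W,\Gamma_x)$ is the normal representation at $x.$ Any tame pair is straight at points with trivial isotropy, where $W=0.$

\begin{lm}\label{lm:charts}
Consider a straight chart $D\times B.$
\begin{enumerate}
\item\label{it:induced}
Let $(z,w)\in D\times B,$ and let $(W',H)$ be the slice at $w.$ The decomposition $D\times W=(D\times W^H)\times W'$ induces a straight chart centered at $(z,w).$
\item\label{it:exp}
For the metric $g$ of $(\omega,J),$ the normal bundle of $D\times\{0\}$ is the Hermitian bundle $D\times W,$ its Levi-Civita connection is $d+A,$ and the normal exponential map is the identity.
\item\label{it:trans}
An arrow between the centers of two straight charts induces a transition map of the form $(z,w)\mapsto(\varphi(z),\tau(z)\,\ell w).$ Here $\varphi$ is a local diffeomorphism, $\ell$ is a unitary isomorphism of linear pairs, and $\tau$ is a smooth map to the group $K$ of the second chart.
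\end{enumerate}
\end{lm}

\begin{lm}\label{lm:straighten}
For any tame pair $(\omega_0,J_0)$ on $\X,$ there is a straight tame pair $(\omega,J)$ that agrees with it outside $U.$ We can take $J$ arbitrarily close to $J_0$ in the $C^0$ norm.
\end{lm}

\subsubsection{The manifold}
Fix a straight tame pair $(\omega,J).$ Consider a straight chart $D\times B$ with group $\Gamma,$ and abbreviate $R=R(W,\Gamma).$ The group $K$ acts on $R$ by biholomorphisms. Write $\xi_R$ for the vector field induced by an element $\xi$ of its Lie algebra. For a tangent vector $(u,v)$ to $D\times R,$ put
\[
\theta_R(u,v)=v+A(u)_R\in TR.
\]
Equip $D\times R$ with the almost complex structure for which $d\pr$ and $\theta_R$ are complex linear. Over the free orbits, this is the structure induced by $J.$ We call $D\times r^{-1}(B/\Gamma)$ the \textbf{resolved chart}. It maps properly onto the open set $D\times B/\Gamma$ of $|\X|.$

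\begin{lm}\label{lm:glue}
The resolved charts glue to a closed almost complex manifold $(Y,J_Y)$ with a continuous surjection $\pi:Y\to|\X|.$ Each resolved chart is the full preimage of its image in $|\X|.$
\end{lm}

From now on, we identify $|\X|\setminus\Sigma$ with its dense preimage in $Y.$

Choose homogeneous generators $p_1,\ldots,p_l,$ of positive degree for the algebra $\C[W]^\Gamma.$ Let $L\subset I(W,\Gamma)$ be the space of elements of degree at most $d.$ Take $d$ so large that $L$ contains a set of generators of the ideal as well as their products with $p_1,\ldots,p_l.$ The group $K$ preserves $L.$ Let $f_1,\ldots,f_q,$ be an orthonormal basis of $L$ for a $K$-invariant Hermitian metric, and put
\[
F(z,w)=\sum_{a=1}^q|f_a(w)|^2.
\]
We call $F$ a \textbf{weight} for the chart. It is invariant under $\Gamma$ and $K,$ and it is positive away from $\Sigma.$

\begin{lm}\label{lm:weights}\leavevmode
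\begin{enumerate}
\item\label{it:curv}
The form $dd^c\log F$ extends smoothly to the resolved chart, and the extension is positive on $\ker d\pr.$
\item\label{it:compare}
Consider two straight charts with normal coordinates $w_1,w_2,$ and weights $F_1,F_2.$ The functions $|w_1|^2-|w_2|^2$ and $\log(F_1/F_2)$ extend smoothly to the intersection of the resolved charts in $Y.$
\end{enumerate}
\end{lm}

The function $|w|^2$ itself is generally not smooth on $Y,$ and neither is $\omega.$

\subsubsection{The symplectic form}
For a cutoff function $\chi$ on $|\X|,$ let $V(\chi)$ denote the interior of $\{\chi=1\},$ and let $Z(\chi)=\supp\chi\setminus V(\chi).$ The set $Z(\chi)$ is compact.

At each point of $\Sigma,$ choose a straight chart $D\times B$ centered there with image in $U,$ and a weight $F.$ Choose a function $\chi$ with values in $[0,1]$ and compact support in the chart, equal to $1$ near the center, that is a smooth function of $z$ and $\sum|p_j(w)|^2.$ This is possible because $\sum|p_j|^2$ is proper on $W$ and vanishes only at the origin. The $p_j$ are holomorphic on $R,$ so $\chi$ is smooth on $Y$ as well as on $\X.$ Next, choose $\alpha>0$ so small that
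\[
\sigma=\omega_D-\alpha\, dd^c|z|^2
\]
is positive near $\pr(\supp\chi).$ Finally, choose $\epsilon>0$ so small that
\[
u=\epsilon-\alpha|z|^2-|w|^2
\]
is negative on $Z(\chi).$ The open set $O=V(\chi)\cap\{u>0\}$ contains the center.

Finitely many of these sets $O_1,\ldots,O_N,$ cover $\Sigma.$ We attach the index $i$ to all data of the $i$th chart. As a zeroth chart, take the manifold $|\X|\setminus\Sigma,$ with $\Gamma_0=1,$ $F_0=1,$ and $u_0=0.$ Let $\chi_0$ be a smooth function with values in $[0,1]$ and compact support in $|\X|\setminus\Sigma$ such that
\begin{equation}\label{eq:cover}
|\X|=V(\chi_0)\cup O_1\cup\cdots\cup O_N.
\end{equation}
Present $\X$ by the groupoid whose object space $X_0$ is the disjoint union of these $N+1$ charts.

\begin{dfn}
For $k>0,$ let $b_k$ be the function on $X_0$ that equals $|\Gamma_i|^{-1}\chi_iF_ie^{ku_i}$ on the $i$th chart. On $|\X|\setminus\Sigma,$ define
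\[
\omega_k=\omega+\frac1k\,dd^c\log\Tr b_k.
\]
\end{dfn}

An object lying over the image of the $i$th chart is the target of exactly $|\Gamma_i|$ arrows from that chart. So,
\begin{equation}\label{eq:trace}
\Tr b_k=\sum_{i=0}^N\chi_iF_ie^{ku_i}.
\end{equation}
By~\eqref{eq:cover}, this function is positive away from $\Sigma$ and equals $1$ near $|\X|\setminus U.$ Thus, $\omega_k$ is well defined and closed, and it equals $\omega$ outside $U.$

\begin{prop}\label{prop:form}
The form $\omega_k$ extends smoothly to $Y.$ For $k$ sufficiently large, it tames $J_Y.$
\end{prop}

\subsection{Straight pairs}\label{ssec:straight}

\begin{proof}[Proof of Lemma~\ref{lm:charts}]
The values of $A$ commute with $\Gamma,$ so they preserve $W^H$ and $W'.$ Thus, $\theta$ splits into two components, and the projection $D\times W\to D\times W^H$ is holomorphic for the structures defined by~\eqref{eq:model}. Also, $|w|^2=|w^H|^2+|w'|^2.$ So, near the given point, $(\omega,J)$ is the model pair with base $D\times W^H,$ fiber $W',$ and connection form the pull-back of $A|_{W'}.$ This proves part~\eqref{it:induced}.

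By~\eqref{eq:coupling}, the distributions $\ker\theta$ and $\ker d\pr$ are $g$-orthogonal, and $g$ restricts to the given metric on each fiber. Since $d|w|=(w/|w|,\theta),$ the gradient of $|w|$ is the radial unit vector field along the fibers. The integral curves of a gradient of unit length are geodesics. So, the normal exponential map is the identity. Let $\nu,\nu',$ be constant vertical vector fields, let $\xi$ be a vector field on $D,$ and let $\tilde\xi=\xi-A(\xi)w$ be its horizontal lift. The inner products of any two of these three fields are constant. Also, $[\nu,\nu']=0$ and $[\tilde\xi,\nu]=A(\xi)\nu.$ The Koszul formula gives
\[
2g(\nabla_{\tilde\xi}\,\nu,\nu')=(A(\xi)\nu,\nu')-(A(\xi)\nu',\nu)=2(A(\xi)\nu,\nu').
\]
This proves part~\eqref{it:exp}.

A transition map preserves $g$ and $J,$ and it intertwines the two isotropy groups through a fixed isomorphism. So, it restricts to a local diffeomorphism $\varphi$ of the fixed sets and commutes with their normal exponential maps. By part~\eqref{it:exp}, it has the form $(z,w)\mapsto(\varphi(z),\ell(z)w),$ where the maps $\ell(z)$ are unitary and all induce the same isomorphism of groups. Part~\eqref{it:trans} follows with $\ell=\ell(0)$ and $\tau(z)=\ell(z)\ell(0)^{-1}.$
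\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm:straighten}]
The orders of the isotropy groups are bounded, and we argue by descending induction on the order $m\geq2.$ Suppose $(\omega,J)$ is straight wherever $|\Gamma_x|>m.$ We modify it inside $U,$ with an arbitrarily small change to $J,$ so that it becomes straight wherever $|\Gamma_x|\geq m.$

Let $S=\{x\in X_0 : |\Gamma_x|=m\}.$ Near each of its points $x,$ the set $S$ is the fixed set of $\Gamma_x.$ So, it is an invariant almost complex submanifold, and $(\omega,J)$ restricts to a tame pair on it. Its $g$-normal bundle $N_S$ is Hermitian. If $\nabla^\perp$ denotes the Levi-Civita connection of $N_S,$ then $\frac12(\nabla^\perp-J\circ\nabla^\perp\circ J)$ is an invariant unitary connection. Let $(\omega',J')$ be the associated model pair on $N_S,$ transported to a neighborhood of $S$ by the normal exponential map. On $TX_0|_S,$ we have $J'=J,$ and the metrics of the two pairs agree by~\eqref{eq:coupling}. By Lemma~\ref{lm:charts}\eqref{it:exp}, the two pairs coincide near any point of $S$ at which $(\omega,J)$ is straight.

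Straightness is an open condition by Lemma~\ref{lm:charts}\eqref{it:induced}, and $|\Gamma_x|\geq m$ is a closed condition. So, by the induction hypothesis, the points of $|S|\subset|\X|$ at which the pair is not straight form a compact set $Q.$ Choose open subsets $Q\subset S_1\Subset S_2\Subset|S|.$ For small $\delta>0,$ the exponential map identifies the orbifold $2\delta$-disk bundle of $N_S$ over a neighborhood of $\overline S_2$ with an open suborbifold contained in $U.$ Let $T$ be the $\delta$-disk bundle over $S_2.$ After decreasing $\delta,$ the two pairs agree on the part of $T$ over $S_2\setminus S_1.$ Points of $T$ off the zero section have isotropy of order less than $m.$ Below, $C$ denotes constants that depend only on the choices made so far.

The closed form $\omega'-\omega$ pulls back to zero on the zero section. So, the homotopy operator of the fiberwise contraction gives an invariant $1$-form $\beta$ on $T$ with
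\[
d\beta=\omega'-\omega,\qquad|\beta|\leq C|w|.
\]
Since $\beta$ is obtained by integrating along radial segments, it vanishes over $S_2\setminus S_1.$ Given $0<\varepsilon<\delta,$ choose a smooth function $\psi:[0,\infty)\to[0,1]$ that equals $1$ near $0,$ vanishes on $[\varepsilon,\infty),$ and satisfies $|\rho\,\psi'(\rho)|\leq\varepsilon.$ A slowly varying function of $\log\rho$ will do. Writing $\psi$ for $\psi(|w|),$ put
\begin{gather*}
\omega''=\omega+d(\psi\beta)=(1-\psi)\omega+\psi\omega'+d\psi\wedge\beta,\\
P=(1-\psi)J+\psi J',\qquad J''=P(-P^2)^{-1/2}.
\end{gather*}
The last formula is the retraction used in~\cite{Gompf}. On the support of $\psi,$ we have $|J'-J|\leq C\varepsilon.$ So, for small $\varepsilon,$ the square root is defined by the binomial series, and $J''$ is an invariant almost complex structure. It equals $P$ wherever $P^2=-1.$ On the support of $\psi,$ the structure $J''$ is within $C\varepsilon$ of both $J$ and $J',$ the metrics of the two pairs differ by at most $C\varepsilon,$ and $|d\psi\wedge\beta|\leq C\varepsilon.$ Therefore,
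\[
\omega''(v,J''v)\geq(1-C\varepsilon)\,g(v,v),
\]
and $(\omega'',J'')$ is tame for small $\varepsilon.$

The new pair equals $(\omega,J)$ outside the closed $\varepsilon$-disk bundle over $\overline S_1,$ which is a compact subset of $T.$ So, it extends to $\X.$ It remains straight at points with $|\Gamma_x|>m$ and at points of $|S|\setminus S_2.$ Near $S_2,$ it equals the model pair $(\omega',J'),$ and local equivariant unitary trivializations of $N_S$ give straight charts. This completes the induction.
\end{proof}

\subsection{Comparing resolved charts}\label{ssec:compare}

\begin{proof}[Proof of Lemma~\ref{lm:glue}]
Consider two straight charts. Over the intersection of their images, and away from $\Sigma,$ both resolved charts are identified with the same subset of $|\X|.$ We claim this identification extends to a diffeomorphism over the whole intersection. By density, an extension is unique, so we may work over a neighborhood of a single point $y\in|\X|.$

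Pass from each chart to the induced straight chart centered at a point over $y,$ as in Lemma~\ref{lm:charts}\eqref{it:induced}. By~\eqref{eq:product}, this does not change the resolved charts over a neighborhood of $y.$ The transition map now has the form given in Lemma~\ref{lm:charts}\eqref{it:trans}. The isomorphism $\ell$ lifts to the blow-ups, and $K$ acts smoothly on the second blow-up. So, the same formula defines a diffeomorphism of the resolved charts near the fibers over $y.$ This proves the claim.

By density, the gluing maps satisfy the cocycle condition and preserve the almost complex structures. The glued space $Y$ is Hausdorff, because points with distinct images are separated in $|\X|,$ and points with the same image lie in one resolved chart. The map $\pi$ is proper over the image of each chart. Since $|\X|$ is compact, so is $Y.$
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm:weights}]
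Put $\zeta=(f_1,\ldots,f_q):W\to\C^q,$ so $F=|\zeta|^2.$ The map $\zeta$ is equivariant for a unitary action of $K$ on $\C^q.$ Since the $f_a$ generate the ideal, $[\zeta]$ extends to a morphism $R\to\C P^{q-1}.$ This morphism is an immersion. Indeed, let $e_1,e_2,\ldots,$ be the generators used in choosing $L.$ The coordinate ring of the $a$th affine chart of the blow-up is generated by the functions $e_b/e_a$ and $p_j=p_je_a/e_a,$ whose numerators lie in $L.$ So, the pull-back $\Omega$ of the Fubini-Study form is a K\"ahler form on $R.$

The differential of $\zeta$ along $W$ is complex linear and takes $\theta$ to $d\zeta+A\zeta.$ Also, $(\zeta,A\zeta)=0.$ So, away from $\Sigma,$ we have $dF=2(\zeta,d\zeta+A\zeta),$ and
\[
d^c\log F=\frac{(i\zeta,d\zeta)}{2|\zeta|^2}+\mu,\qquad\mu=\frac{(i\zeta,A\zeta)}{2|\zeta|^2}.
\]
With the Fubini-Study form suitably normalized, it follows that $dd^c\log F=\Omega+d\mu.$ The coefficients of $\mu$ depend smoothly on $z$ and $[\zeta],$ so $\mu$ extends smoothly to $D\times R.$ It pulls back to zero on each fiber $\{z\}\times R.$ This proves part~\eqref{it:curv}.

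For part~\eqref{it:compare}, we use the following observation. If finitely many holomorphic functions generate an invertible ideal sheaf with local generator $e,$ the sum of their squared moduli is $|e|^2$ times a positive smooth function. So, the ratio of two such sums for the same ideal sheaf is smooth and positive.

As in the proof of Lemma~\ref{lm:glue}, it suffices to consider two cases. In the first, one chart is induced by the other. Then $|w|^2-|w'|^2=|w^H|^2$ is a smooth function on the base of the induced chart. The two weights are formed from generators of the same invertible ideal sheaf by Definition~\ref{dfn:nat}\eqref{it:slice}. In the second case, the charts are related as in Lemma~\ref{lm:charts}\eqref{it:trans}. Then $|w_1|=|w_2|,$ and $K$-invariance gives $F_2(\tau(z)\ell w_1)=F_2(\ell w_1).$ By Definition~\ref{dfn:nat}\eqref{it:iso}, the functions $F_2\circ\ell$ and $F_1$ are formed from generators of the same ideal. In both cases, the observation completes the proof.
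\end{proof}

\subsection{Positivity}\label{ssec:form}

Abbreviate $V_i=V(\chi_i)$ and $Z_i=Z(\chi_i).$ We first show that each summand of~\eqref{eq:trace} is cut off only where another summand has a larger exponent.

\begin{lm}\label{lm:gap}
There is $\kappa>0$ with the following property. For each $i$ and each $y\in Z_i,$ there is $j$ such that $y\in V_j$ and $u_j(y)\geq u_i(y)+\kappa.$
\end{lm}
\begin{proof}
If $y\in Z_0,$ then~\eqref{eq:cover} gives $y\in O_j$ for some $j\geq1,$ so $u_j(y)>0=u_0(y).$ If $y\in Z_i$ with $i\geq1,$ then $u_i(y)<0,$ while~\eqref{eq:cover} gives $j\geq0$ with $y\in V_j$ and $u_j(y)\geq0.$ In both cases, $u_j-u_i$ has a positive lower bound on a neighborhood of $y$ contained in $V_j.$ The lemma follows from the compactness of the sets $Z_i.$
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:form}]
Fix a Riemannian metric on $Y,$ and put
\[
h_i=F_ie^{ku_i},\qquad\Theta_i=k\omega+dd^c\log h_i.
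\]
Then $\Theta_0=k\omega.$ For $i\geq1,$ the term $dd^c|w|^2$ in~\eqref{eq:model} cancels against the corresponding term of $dd^cu_i.$ Since $\pr$ is holomorphic, we are left with
\[
\Theta_i=k\pr^*\sigma_i+dd^c\log F_i.
\]
By Lemma~\ref{lm:weights}\eqref{it:curv}, this form is smooth on the $i$th resolved chart. By Lemma~\ref{lm:thurston}, there are $\lambda>0$ and $k_0\geq1$ such that for $k\geq k_0,$
\begin{equation}\label{eq:lower}
\Theta_i[v]\geq\lambda|v|^2\qquad\text{on }\pi^{-1}(\supp\chi_i).
\end{equation}
We may include $i=0$ here, because $\supp\chi_0$ is a compact subset of $|\X|\setminus\Sigma.$

By Lemma~\ref{lm:weights}\eqref{it:compare}, the functions $u_i-u_j$ and $\log(F_i/F_j)$ are smooth near the compact set $\pi^{-1}(\supp\chi_i\cap\supp\chi_j).$ When one of the indices is zero, this is automatic. So, the ratio
\[
h_{ij}=h_i/h_j=(F_i/F_j)\,e^{k(u_i-u_j)}
\]
is smooth and positive there. On the same compact set, for $k\geq1,$ we have
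\begin{equation}\label{eq:jets}
|\nabla^\nu h_{ij}|\leq Ck^\nu e^{k(u_i-u_j)},\qquad\nu=0,1,2.
\end{equation}
Here and below, $C$ denotes constants independent of $k$ and of the point.

Let $\tilde y\in Y$ and $y=\pi(\tilde y).$ The set of indices $i$ with $y\in V_i$ is non-empty by~\eqref{eq:cover}. Among them, choose $j$ with $u_j(y)$ maximal. Near $\tilde y,$ define smooth functions
\[
G=\sum_{i\,:\,y\in V_i}h_{ij},\qquad G'=\sum_{i\,:\,y\in Z_i}\chi_ih_{ij}.
\]
We have $G\geq h_{jj}=1$ and $G'\geq0.$ The cutoff functions with other indices vanish near $y.$ So, $\Tr b_k=h_j(G+G'),$ and
\begin{equation}\label{eq:split}
k\omega_k=\big(\Theta_j+dd^c\log G\big)+dd^c\log(1+G'/G).
\end{equation}
The right-hand side is smooth near $\tilde y,$ which proves the first assertion.

Now let $k\geq k_0.$ Since $\Theta_j+dd^c\log h_{ij}=\Theta_i,$ Lemma~\ref{lm:logsum} and~\eqref{eq:lower} give
\[
\big(\Theta_j+dd^c\log G\big)[v]\geq\lambda|v|^2,\qquad v\in T_{\tilde y}Y.
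\]
By the choice of $j,$ we have $u_i(y)\leq u_j(y)$ when $y\in V_i.$ By Lemma~\ref{lm:gap}, we have $u_i(y)\leq u_j(y)-\kappa$ when $y\in Z_i.$ The $\chi_i$ are smooth on $Y$ and independent of $k.$ So,~\eqref{eq:jets} shows that at $\tilde y,$
\[
|\nabla^\nu G|\leq Ck^\nu,\qquad|\nabla^\nu G'|\leq Ck^\nu e^{-\kappa k},\qquad\nu=0,1,2.
\]
As $G\geq1,$ the last term of~\eqref{eq:split} has norm at most $Ck^2e^{-\kappa k}$ at $\tilde y.$ We conclude that
\[
k\omega_k[v]\geq\big(\lambda-Ck^2e^{-\kappa k}\big)|v|^2
\]
on all of $Y.$ For large $k,$ the coefficient is positive.
\end{proof}

\section{Properties of the resolution}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:gen}}
Denote the given symplectic form by $\omega_0,$ and choose $J_0$ tamed by it. Let $(\omega,J)$ be a straight pair given by Lemma~\ref{lm:straighten}, with $J$ so close to $J_0$ that $\omega_0$ also tames $J.$ Let $(Y,J_Y)$ and $\pi$ be given by Lemma~\ref{lm:glue}, and put $\omega_Y=\omega_k$ for large $k.$ By Proposition~\ref{prop:form}, this form is smooth and tames $J_Y.$ It is closed because it is closed on a dense open set. Outside $\pi^{-1}(U),$ we have $\omega_Y=\omega=\omega_0.$ Thus, we have a symplectic resolution of $(\X,\omega_0)$ supported in $U.$ The resolved charts show that it is modeled on the blow-ups.

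Suppose the blow-ups are crepant, so $\X$ is Gorenstein. In a straight chart, let $\vol_D$ be a nowhere vanishing section of the canonical bundle of $(D,J_D).$ Since $(d\pr,\theta)$ is a complex linear isomorphism, the form
\[
\pr^*\vol_D\wedge\vol_W(\theta,\ldots,\theta)
\]
is a $\Gamma$-invariant frame of $K_\X.$ Likewise,
\[
\pr^*\vol_D\wedge\vol_R(\theta_R,\ldots,\theta_R)
\]
is a frame of $K_Y$ on the whole resolved chart. Away from $\Sigma,$ the differential of $\pi$ identifies the two frames. So, the isomorphism $\pi^*K_\X\to K_Y$ extends over the resolved chart. The extensions agree on overlaps by density, and the resolution is crepant. \qed

\subsection{Proof of Theorem~\ref{thm:main}}

\subsubsection{Proof of Theorem~\ref{thm:main}\ref{it:crep} and~\ref{it:model}}
Let $M$ be a common multiple of the orders of the isotropy groups, and consider the natural family of Lemma~\ref{lm:hilb}\eqref{it:natural}. An ideal and its positive powers have the same blow-up. So, by Lemma~\ref{lm:hilb}\eqref{it:blow}, the blow-ups of this family are the equivariant Hilbert schemes. For the normal representations of $\X,$ they are smooth and crepant by Proposition~\ref{prop:BKR}. This is the only use of the dimension in parts~\ref{it:crep}-\ref{it:pi1}. Theorem~\ref{thm:gen} now gives the desired resolution. If $K_\X$ is trivial, then so is $K_Y\simeq\pi^*K_\X,$ and $c_1(Y)=0$ in integral cohomology. \qed

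\subsubsection{Proof of Theorem~\ref{thm:main}\ref{it:pi1}}
A resolution of a normal complex analytic space with quotient singularities induces an isomorphism of fundamental groups~\cite[Theorem~7.8]{Kollar}. Since $B/\Gamma$ is contractible, each resolved chart is connected and simply connected. The images of straight charts form a basis of the topology of $|\X|.$ It follows that $\pi_*$ takes locally constant sheaves of sets to locally constant sheaves, and that $\pi_*$ and $\pi^{-1}$ are inverse equivalences between the two categories of such sheaves. So, $\pi$ induces an isomorphism of fundamental groups. \qed

\subsubsection{Proof of Theorem~\ref{thm:main}\ref{it:betti}}
We take cohomology with rational coefficients. We use two facts about a crepant resolution $R\to W/\Gamma$ with $\Gamma\subset SL(W).$
\begin{enumerate}[label=(\roman*)]
\item\label{it:age}
The odd cohomology of $R$ vanishes, and $\dim H^{2j}(R)$ is the number of conjugacy classes of age $j$ in $\Gamma$~\cite{IR,Batyrev}.
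\item\label{it:curves}
If $\dim W=2,$ the irreducible curves in $r^{-1}(0)$ are in bijection with the non-trivial conjugacy classes of $\Gamma.$ The bijection assigns to $\gamma$ the valuation determined by its eigenspaces and eigenvalues~\cite{IR}. So, it is compatible with isomorphisms of linear pairs.
\end{enumerate}
The dilations of $W$ lift to $R=\Hilb(W,\Gamma).$ The contracting dilations preserve each set $r^{-1}(B/\Gamma)$ and move any compact set into it. Hence, these neighborhoods of $r^{-1}(0)$ are weakly homotopy equivalent to $R,$ and $H^*(r^{-1}(0))=H^*(R).$

Let $\Sigma^\circ\subset\Sigma$ be the set of points with $\dim_\C N_x=2.$ It is an oriented surface, and $\Sigma\setminus\Sigma^\circ$ is finite. Let $\cH^q$ be the $q$th higher direct image of the constant sheaf $\Q$ under $\pi.$ Its stalks are the cohomology groups of the fibers. By~\ref{it:age}, we have $\cH^0=\Q,$ the sheaf $\cH^2$ is supported on $\Sigma,$ and $\cH^4$ has finite support and total dimension $p.$ The other direct images vanish.

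Let $\widetilde\Sigma\to\Sigma^\circ$ be the part of the twisted sectors lying over $\Sigma^\circ.$ It is a finite covering whose fibers are the sets of non-trivial conjugacy classes. Its total space is obtained from the $c$ closed surfaces by removing finitely many points. By Lemma~\ref{lm:charts}\eqref{it:trans} and~\ref{it:curves}, the restriction of $\cH^2$ to $\Sigma^\circ$ is the direct image of the constant sheaf on $\widetilde\Sigma.$ Therefore,
\[
H^2(|\X|,\cH^2)=H^2_c(\Sigma^\circ,\cH^2)=H^2_c(\widetilde\Sigma)=\Q^c,
\]
and likewise $H^j(|\X|,\cH^2)=0$ for $j>2.$

Consequently, any non-zero differential in the Leray spectral sequence of $\pi$ must land in the bottom row. The space $|\X|$ satisfies rational Poincar\'e duality~\cite{Satake}, and $\pi$ has degree one. So, $\pi^*$ is injective, and these differentials vanish as well. We obtain
\[
b_1(Y)=b_1(|\X|),\qquad b_4(Y)=b_4(|\X|)+c+p.
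\]
Poincar\'e duality gives the formula for $b_2.$

It remains to compute $b_3.$ Both $Y$ and the inertia space are fiber bundles over $|\X|\setminus\Sigma$ and over each component of $\Sigma^\circ.$ By~\ref{it:age}, their fibers over any point $x$ have the same Euler characteristic, namely, the number of conjugacy classes of $\Gamma_x.$ By additivity of the Euler characteristic $e$ with compact supports, the two spaces have the same Euler characteristic, that is,
\[
e(Y)=e(|\X|)+\sum_{i=1}^c(2-2g_i)+2p.
\]
On the other hand, the Betti numbers found above give
\[
e(Y)-e(|\X|)=2(c+p)-\big(b_3(Y)-b_3(|\X|)\big).
\]
Comparing the two equations, we find $b_3(Y)=b_3(|\X|)+2\sum g_i.$ \qed

\end{document}
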